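\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\pf}[1][]{\noindent{\bf Proof#1}\ }
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\dc}{\delta_{\rm c}}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\di}{{\rm d}}
\newcommand{\ti}{\tilde}
\newcommand{\Bi}{{\cal B}}
\newcommand{\Ei}{{\cal E}}
\newcommand{\Fi}{{\cal F}}
\newcommand{\Gi}{{\cal G}}

\begin{document}

\title{Mean-field behavior of the contact process\\ on groups of fast growth}
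\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the contact process has mean-field critical behavior on
every nonamenable group, on every group of exponential growth, and more
generally whenever the volume $V(n)$ of balls satisfies
$\log V(n)/(\log n)^8\to\infty$. In particular, the critical process has
bounded expected size and lives until time $t$ with probability of order
$1/t$. The infection rates need only be invariant, summable and
irreducible, and no small parameter is involved.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Swart \cite{Swa09} proved that the critical contact process on a
nonamenable group dies out. He also suggested that what makes trees
different from $\Z^d$ may be growth rather than nonamenability, so that
processes on amenable groups such as the lamplighter group could behave
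like perturbed branching processes. His argument is qualitative. It gives
no rate of extinction, and it does not apply to amenable groups.

At the critical point, resembling a branching process has a precise
meaning. The expected number of infected sites should stay bounded, the
probability of living until time $t$ should be of order $1/t$, and at
distance $\eps$ from criticality the susceptibility and the survival
probability should be of order $1/\eps$ and $\eps$, respectively. This is
called {\em mean-field behavior}. Barsky and Wu \cite{BW98} derived the last
two properties from a triangle condition. That condition was verified for
regular trees \cite{Wu95,Sch98}, for highly nonamenable unimodular
transitive graphs \cite{Sch01}, and, by the lace expansion, for $\Z^d$ when
$d$ is very large or when $d>4$ and the rates are sufficiently spread out
\cite{Sak01}. For the decay like $1/t$ in the spread-out model, see
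\cite{HH13}. Each of these results needs a tree structure or a small
parameter. For unoriented percolation, the triangle condition has recently
been proved on all nonamenable quasi-transitive graphs \cite{OAI26}, with
essential use of the spectral gap. For the contact process on general
groups, even extinction at criticality is recorded as open in \cite{CS26}.

We show here that a lower bound on the volume growth, much weaker than
exponential growth, implies mean-field behavior by itself. The group may be
amenable, and the rates may be asymmetric and of infinite range.

\subsection{Set-up}

Let $\La$ be a countable group with unit element $0$. In the
{\em $(\La,a,\de)$-contact process}, an infected site $i$ infects
$j\neq i$ at rate $a(i,j)$ and recovers at rate $\de$. We assume that
$a(ki,kj)=a(i,j)$ and that $\sum_ia(0,i)<\infty$, and we choose the unit of
time so that this sum equals one. Our only further assumption is that there
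is a finite set $\De\subset\{i:a(0,i)>0\}$ with
\begin{equation}\label{grow}
\lim_{n\to\infty}\frac{\log V(n)}{(\log n)^8}=\infty,
\qquad\mbox{where}\quad V(n):=\big|(\De\cup\De^{-1}\cup\{0\})^n\big|.
\end{equation}

Let $\eta^A_t$ be the set of infected sites at time $t$ for the process
started in $A$. We abbreviate $\eta^i_t:=\eta^{\{i\}}_t$ and
$\eta_t:=\eta^0_t$, and we put
\[
\tau_t(i):=\P[i\in\eta_t],\qquad m_t:=\E\big[|\eta_t|\big],\qquad
\bar m_t:=\sup_{u\le t}m_u,\qquad\rho_t:=\P[\eta_t\neq\emptyset].
\]
The {\em susceptibility}, the {\em survival probability} and the
{\em exponential growth rate} are
\[
\chi:=\int_0^\infty m_t\,\di t,\qquad\theta:=\lim_{t\to\infty}\rho_t,\qquad
r:=\lim_{t\to\infty}\tfrac1t\log m_t=\inf_{t>0}\tfrac1t\log m_t .
\]
We write $m_t(\de)$, $\chi(\de)$, etc.\ when the recovery rate needs to be
shown. The critical recovery rate $\dc:=\sup\{\de:\theta(\de)>0\}$ lies in
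$(0,1]$, by comparison with a one-dimensional process
\cite[Lemma~4.18]{Swa07} and with a branching process. We use the following
known facts:
\begin{equation}\label{known}
m_t(\dc)\ge1\quad(t\ge0),\qquad r(\de)<0\quad(\de>\dc),\qquad
\theta(\de)\ge c(\dc-\de)\quad(\de<\dc).
\end{equation}
The first follows from \cite[Thm~1.2 (b), (c)]{Swa09}. The others are due
to Aizenman and Jung \cite{AJ07}; see \cite{Swa18} for a proof in our
setting. Throughout, $c$ and $C$ are positive constants that depend only
on $\La$, $a$ and $\De$, and $|f|$ is the sum of a nonnegative function $f$.

\subsection{Critical behavior}

\begin{theorem}{\bf(Mean-field behavior)}\label{T:main}
Assume (\ref{grow}). Then:
\begin{itemize}
\item[\rm(a)] $1\le m_t(\dc)\le C$ for all $t\ge0$.
\item[\rm(b)] $c/t\le\rho_t(\dc)\le C/t$ for all $t\ge1$.
\item[\rm(c)] $1/\eps\le\chi(\dc+\eps)\le C/\eps$ and
$-\eps\le r(\dc+\eps)\le-c\eps$ for all $0<\eps\le1$.
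\item[\rm(d)] $c\eps\le\theta(\dc-\eps)\le C\eps$ for all $0<\eps<\dc$.
\item[\rm(e)] At $\de=\dc$, one has
$\lim_{t\to\infty}t^p\sup_i\tau_t(i)=0$ for every $p<\infty$.
\end{itemize}
\end{theorem}

Parts (a) and (e) imply the triangle condition
$\int_0^\infty\!\int_0^\infty\sum_{ij}\tau_s(i)\tau_t(i^{-1}j)
\tau_{s+t}(j)\,\di s\,\di t<\infty$ at $\dc$. Call the rates
{\em irreducible} if $\{i:a(0,i)>0\}$ generates $\La$ as a group.

\begin{corollary}{\bf(Nonamenable and fast growing groups)}\label{C:main}
Statements {\rm(a)--(e)} hold for all irreducible rates if $\La$ is
nonamenable, or if $\La$ is finitely generated and its balls of large
radius $n$ contain at least $\exp(n^\alpha)$ points, for some $\alpha>0$.
\end{corollary}

This includes all groups of exponential growth, as well as Grigorchuk's
groups of intermediate growth \cite{Gri84}.

\subsection{Spreading of the infection}

The main difficulty is to show that a nearly critical process makes any use
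of the space that is available. A priori, the infection might remain in a
small region and keep colliding with itself there. The next result excludes
this. It says that after a short time, a nonnegligible part of the expected
mass is spread very thinly.

\begin{proposition}{\bf(Spreading)}\label{P:spread}
Assume (\ref{grow}), let $\de>\dc$ be close to $\dc$, and put
$X:=\chi(\de)$. Then there are an integer $s\ge1$ and a function
$J:\La\to[0,\infty)$ such that
\[
J\le\tau_s,\qquad J\le X^{-20},\qquad
\max\{s,\bar m_s,1/|J|\}\le X^{o(1)}\quad\mbox{as }\de\downarrow\dc .
\]
\end{proposition}

We construct $J$ from a convolution that contains many independent random
walk steps. If the process has a large expected lifetime, then a restart
argument supplies these steps. If it does not, then open paths have few
detours, and we can concatenate connections by a second moment method.
Concatenation loses mass. We recover it by letting the concatenated piece
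occur at an arbitrary time in a much longer interval. Each round of this
procedure doubles the number of steps.

\subsection{Discussion, open problems, and outline}

Two ideas are taken from \cite{OAI26}. One is that a cheaply produced,
widely spread kernel yields a differential inequality in the style of
\cite{AN84}. The other is to compare the model with one in which certain
spreading connections are suppressed. Our construction of the kernel is
different. It relies on the direction of time and needs no spectral gap.
Restart arguments are classical for the contact process \cite{Dur84}.
Lemma~\ref{L:Jan} is a version of Janson's inequality \cite{Jan90,RW15},
and Lemma~\ref{L:Nash} follows Coulhon and Saloff-Coste \cite{CS93}. To
deduce part (b) of the theorem from part (c), we combine a recursion of the
type in \cite{KN09} with the entropy method of \cite{DM23,Hut22}.

Our method leaves the following problems open.
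\begin{enumerate}
\item Prove Theorem~\ref{T:main}~(a)--(d) whenever $V(n)\ge cn^5$. Our
proof does not reach polynomial growth, and we have not tried to optimize
the exponent $8$ in (\ref{grow}).
\item Prove that $m_t(\dc)$ and $t\rho_t(\dc)$ converge as $t\to\infty$.
\item Treat transitive lattices that are not groups, especially
nonunimodular ones.
\end{enumerate}
Section~\ref{S:basic} collects general tools.
Proposition~\ref{P:spread} is proved in Section~\ref{S:spread}, and
Theorem~\ref{T:main} and Corollary~\ref{C:main} in Section~\ref{S:proof}.
Unless stated otherwise, $\dc\le\de\le2$.

\section{Construction and basic properties}\label{S:basic}

\subsection{Graphical representation}

Let $\om$ consist of independent Poisson processes of arrows from $i$ to
$j$, of rate $a(i,j)$, and of recovery marks at each site, of rate $\de$. A
{\em path} is a $\La$-valued step function on a compact time interval. It
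is {\em open} if it jumps only along arrows and meets no recovery mark. We
write $x\leadsto y$ if an open path leads from the space-time point $x$ to
$y$. Then $\eta^A_t=\{j:(i,0)\leadsto(j,t)\mbox{ for some }i\in A\}$.

Following paths backwards gives the process $\eta^\dagger$ with rates
$a^\dagger(i,j):=a(j,i)$, whose quantities we mark with a dagger. Since
$\tau^\dagger_t(i)=\tau_t(i^{-1})$, we have $m^\dagger_t=m_t$. We also have
the elementary bounds $m_{t+u}\le m_tm_u$ and
$e^{-\de u}m_t\le m_{t+u}\le e^um_t$. They imply
\begin{equation}\label{mchi}
\sup_tm_t\le2\chi\qquad\mbox{and}\qquad
\sqrt{m_t}\le\frac1t\int_0^t\sqrt{m_um_{t-u}}\,\di u
\le\frac1t\int_0^tm_u\,\di u .
\end{equation}
Additional recovery marks of rate $\eps$ miss a given path of duration $t$
with probability $e^{-\eps t}$. Hence, for all $\de,\eps\ge0$,
\begin{equation}\label{compare}
m_t(\de+\eps)\ge e^{-\eps t}m_t(\de),\qquad
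\rho_t(\de+\eps)\ge e^{-\eps t}\rho_t(\de).
\end{equation}
With (\ref{known}), this shows that $\chi$ is finite and continuous on
$(\dc,\infty)$ and that $\chi(\dc+\eps)\ge1/\eps$.

\subsection{Conditioning on an open path}

A function of $\om$ is {\em increasing} if adding arrows or removing
recovery marks cannot decrease it. Increasing functions are positively
correlated, by the Harris inequality \cite[Ch.~20]{LP17}. For a path $\ga$,
let $\om^\ga$ be obtained from $\om$ by adding the arrows of $\ga$ and
removing the recovery marks on $\ga$. A {\em family} is a measurable set
$\Gi$ of paths on a common time interval, with initial sites in a finite
set. Let $O(\Gi)$ be the event that some path in $\Gi$ is open.

\begin{lemma}{\bf(One path suffices)}\label{L:path}
For each family $\Gi$ and each increasing $f\ge0$,
\[
\E\big[f(\om)1_{O(\Gi)}\big]\le\P[O(\Gi)]\,\sup_{\ga\in\Gi}\E[f(\om^\ga)].
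\]
\end{lemma}
\pf Almost surely, finitely many paths in $\Gi$ are open. Fix a measurable
total order on $\Gi$, and let $U_\ga$ be the event that no path preceding
$\ga$ is open in $\om^\ga$. We decompose according to the first open path.
The Mecke formula \cite[Ch.~4]{LP17} gives a measure $\kappa$ on $\Gi$, not
depending on $f$, such that
\[
\E\big[f(\om)1_{O(\Gi)}\big]
=\int\kappa(\di\ga)\,\E\big[f(\om^\ga)1_{U_\ga}\big].
\]
Since $U_\ga$ is decreasing, the integrand is at most
$\E[f(\om^\ga)]\P[U_\ga]$. Taking $f=1$ shows that
$\int\kappa(\di\ga)\P[U_\ga]=\P[O(\Gi)]$.\qed

\begin{lemma}{\bf(Second moment and lower tail)}\label{L:Jan}
Let $S=\sum_k\nu_k1_{O(\Gi_k)}$ with $\nu_k\ge0$ and $\E[S]<\infty$.
Suppose that for each $\ga\in\bigcup_k\Gi_k$ there is an increasing
$Y_\ga\ge0$ with $S(\om^\ga)\le S(\om)+Y_\ga(\om)$ and $\E[Y_\ga]\le D$.
Then
\[
\E[S^2]\le\E[S]\big(\E[S]+D\big)\qquad\mbox{and}\qquad
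\P\big[S\le\tfrac12\E[S]\big]\le e^{-\E[S]/(8D)}.
\]
\end{lemma}
\pf For the first bound, apply Lemma~\ref{L:path} to $f=S$. For the second,
put $\phi(\lambda):=\E[e^{-\lambda S}]$. The inequalities of Harris and
Jensen give $\E[e^{-\lambda S(\om^\ga)}]\ge\phi(\lambda)e^{-\lambda D}$. So
Lemma~\ref{L:path}, applied to $f=1-e^{-\lambda S}$, yields
\[
-\phi'(\lambda)=\E[Se^{-\lambda S}]\ge\E[S]\phi(\lambda)(1-\lambda D).
\]
Thus $\log\phi(\lambda)\le-\E[S](\lambda-\lambda^2D/2)$. Now use Markov's
inequality with $\lambda=1/(2D)$.\qed

\subsection{Covariance formula}

Put $b(i,i'):=a(i,i')+\de1_{\{i=i'\}}$, so that $\sum_{i'}b(i,i')\le3$. The
covariance formula \cite[Prop.~2.2]{Swa09} holds, with the same proof, for
the Markov chain $(\eta^k_t,\eta^{k'}_t)$. The two components jump together
only through an arrow or mark at a site $i$ that is infected in both. Each
then gains or loses the same site $i'$. By additivity, a change at $i'$ at
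time $u$ alters the probability that $j$ is infected at time $t$ by at most
$\tau_{t-u}(i'^{-1}j)$. Therefore
\begin{equation}\label{cov}
\begin{split}
0&\le{\rm Cov}\big(1_{\{j\in\eta^k_t\}},1_{\{j'\in\eta^{k'}_t\}}\big)\\
&\le\int_0^t\sum_{i,i'}b(i,i')\,\P[i\in\eta^k_u\cap\eta^{k'}_u]\,
\tau_{t-u}(i'^{-1}j)\,\tau_{t-u}(i'^{-1}j')\,\di u .
\end{split}
\end{equation}
Summing over $j,j'$ gives, for $\eta$ and likewise for $\eta^\dagger$,
\begin{equation}\label{second}
\E\big[|\eta_t|^2\big]\le(1+3t)\bar m_t^3 .
\end{equation}

For finite $A,B\subset\La$, write
$\langle A,f,B\rangle:=\sum_{i\in A,\,j\in B}f(i^{-1}j)$. Given $s\ge1$ and
$Q\subset\La$, let
\begin{equation}\label{Zdef}
Z(A,B):=\big|\{(i,j)\in A\times B:\ i^{-1}j\in Q,\ j\in\eta^i_s\}\big|.
\end{equation}

\begin{lemma}{\bf(Counting connections)}\label{L:Z}
One has $\E[Z(A,B)]=\langle A,\tau_s1_Q,B\rangle$ and
${\rm Var}(Z(A,B))\le\langle A,\xi_s,B\rangle$, where $\xi_s\ge0$ does not
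depend on $A,B,Q$ and satisfies $|\xi_s|\le Cs^2\bar m_s^5$.
\end{lemma}
\pf Since all covariances are nonnegative, we may take
$\xi_s(j):=\sum_{k,j'}{\rm Cov}(1_{\{j\in\eta^0_s\}},
1_{\{j'\in\eta^k_s\}})$. By shift invariance,
$\sum_{i,k}\P[i\in\eta^0_u\cap\eta^k_u]=\E[|\eta^\dagger_u|^2]$. The bound
on $|\xi_s|$ now follows from (\ref{cov}) and (\ref{second}).\qed

\subsection{Convolutions}

On any group, let $(f*g)(x):=\sum_yf(y)g(y^{-1}x)$. Fix $c_0>0$ so small
that for all $\de\in[\dc,2]$ and $i\in\De\cup\{0\}$, with probability at
least $3c_0$, one has $\eta_1=\{i\}$ and $(i,1)$ is reached from $(0,0)$ by
an open path with at most one jump. A {\em step} is a probability law on
$\La$ that is at least $c_0$ at each point of $\De\cup\{0\}$.

\begin{lemma}{\bf(Many steps)}\label{L:Nash}
If $P$ is a convolution of probability laws on $\La$, at least $N$ of which
are steps, then $\sup_iP(i)^2\le\max\{4/V(n),e^{-cN/n^2}\}$ for all $n\ge1$.
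\end{lemma}
\pf Let $\|\cdot\|$ be the $\ell^2$-norm. Convolution with a probability
law does not increase it. For a probability law $f$, put
$d(f):=\max_{i\in\De}\|f-f*1_{\{i\}}\|$. If $g$ is a step, then
\[
\|f\|^2-\|f*g\|^2=\tfrac12\sum_{i,j}g(i)g(j)\|f*1_{\{i\}}-f*1_{\{j\}}\|^2
\ge c_0^2d(f)^2 .
\]
If $u$ is the uniform law on the ball of radius $n$, then
$\|f-f*u\|\le n\,d(f)$ and $\|f*u\|\le V(n)^{-1/2}$. So as long as
$\|f\|^2\ge4/V(n)$, we have $d(f)\ge\|f\|/(2n)$, and each step multiplies
$\|f\|^2$ by at most $1-c_0^2/(4n^2)$.\qed

\section{Spreading of the infection}\label{S:spread}

In this section $\de>\dc$, and all statements are made for sufficiently
large $X=\chi(\de)$. Space-time points lie in the group $\La\times\Z$,
whose unit is $o:=(0,0)$. We call $h(i,n):=n$ the {\em height} of $(i,n)$,
and we put $\tau(x):=\P[o\leadsto x]$.

\subsection{Slow paths}

Let $\ell:=\lceil\log X\rceil$. We call the time interval $[n-1,n]$
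{\em slab $n$}. A path is {\em slow} if it jumps at most $\ell$ times in
each slab. Write $x\to y$ if a slow open path leads from $x$ to $y$. This
relation is transitive, and it defines a discrete-time Markov chain
$\ti\eta^A_n\subset\eta^A_n$. Define $\ti\tau$ and $\ti m_n$ accordingly,
and put
\[
\pi_n(A):=\E\big[|\ti\eta^A_n|\big],\qquad
M_n:=\max_{0\le k\le n}\ti m_k,\qquad
\chi_n:=\sum_{k=0}^n\ti m_k,\qquad\sigma_n:=\rho_n+\rho^\dagger_n .
\]
The expected number of open paths from a given site with $k$ jumps in unit
time is at most $1/k!$. By (\ref{mchi}), it follows that
$m_n-\ti m_n\le n(2X)^2\sum_{k>\ell}1/k!$. Hence
\begin{equation}\label{slow}
\ti m_n\ge m_n-\tfrac14\qquad\mbox{and}\qquad\bar m_n\le4M_n
\qquad(n\le X^2).
\end{equation}

We now bound the effect of opening a slow path $\ga$. It visits at most
$\ell+1$ sites during the closed interval $[n-1,n]$. Let $\ga^+_n$ consist
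of these sites and of all sites that can be reached from them along arrows
of $\om$ in slab $n$, in increasing order of time and ignoring recoveries.
Define $\ga^-_n$ in the same way, going backwards in time. Comparison with a
Yule process gives $\E[|\ga^\pm_n|^2]\le C\ell^2$. Using connections in
$\om$, put
\[
\Fi_{n,k}:=\{i:\ga^+_{n-k}\times\{n-k\}\to(i,n)\},\qquad
\Bi_{n,k}:=\{i:(i,n)\to\ga^-_{n+k+1}\times\{n+k\}\},
\]
\[
\Ei_{n,k}:=\{i\in\Fi_{n,k}:(i,n)\to\La\times\{n+k\}\}\cup
\{i\in\Bi_{n,k}:\La\times\{n-k\}\to(i,n)\}.
\]
These sets are increasing in $\om$.

\begin{lemma}{\bf(Detours)}\label{L:det}
Uniformly in $\ga$, the sets $\Fi_{n,k}$ and $\Bi_{n,k}$ have expected size
at most $C\ell\ti m_k$, and $\Ei_{n,k}$ has expected size at most
$C\ell\ti m_k\sigma_k$. For two such sets, with indices $(n,k)$ and
$(n',k')$ satisfying $n+k<n'-k'$, the expected product of the sizes is at
most the product of these bounds.
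\end{lemma}
\pf Condition on $\om$ outside the time interval $[n-k,n+k]$. The
conditional expected sizes are at most $|\ga^+_{n-k}|+|\ga^-_{n+k+1}|$
times $\ti m_k$ and $\ti m_k\sigma_k$, respectively. For two sets,
condition on $\om$ outside both intervals. This determines the four sets
$\ga^\pm$ involved and makes the two sizes independent. Conclude by
Cauchy--Schwarz.\qed

These sets arise as follows. Let $\ga'$ be a slow path that is open in
$\om^\ga$. Call slab $n$ {\em new} if the part of $\ga'$ in it is not open
in $\om$. In that case $\ga'$ meets $\ga$ in this slab, and it lies in
$\ga^-_n$ at time $n-1$ and in $\ga^+_n$ at time $n$. Suppose that $\ga'$
passes through $(i,n)$. Let $k_-$ and $k_+$ be the numbers of consecutive
slabs of $\ga'$, directly below and directly above time $n$, that are not
new. Then:
\begin{itemize}
\item[(F)] If there is a new slab below $n$, or $\ga'$ starts where $\ga$
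starts, then $i\in\Fi_{n,k_-}$.
\item[(B)] If there is a new slab above $n$, or $\ga'$ ends where $\ga$
ends, then $i\in\Bi_{n,k_+}$.
\item[(E)] If (B) applies, and either (F) applies or $k_-\ge k_+$, then
$i\in\Ei_{n,k_-\wedge k_+}$.
\end{itemize}
For example, (F) shows that Lemma~\ref{L:Jan} applies to
$S=|\ti\eta^A_n|$ with $Y_\ga=\sum_{k\le n}|\Fi_{n,k}|$. This gives
\begin{equation}\label{size}
\E\big[|\ti\eta_n|^2\big]\le C\ell\ti m_n\chi_n,\qquad
\P\big[|\ti\eta^A_n|\le\tfrac12\pi_n(A)\big]
\le e^{-c\pi_n(A)/(\ell\chi_n)}.
\end{equation}

\subsection{A doubling bound}

Let $H$ be the least integer with $m_H\le\frac12$. Then $m_t\ge c$ on
$[0,H]$, so $H\le CX$. By submultiplicativity, $\rho_{kH}\le2^{-k}$ and
$X\le2H\bar m_H$. We next show that the expected size cannot grow too
suddenly, because large sets would then keep reproducing themselves for a
time much longer than $H$.

\begin{lemma}{\bf(Doubling)}\label{L:doub}
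One has $M_{2s}\le C\ell^3s^2M_s$ for all $s\ge1$.
\end{lemma}
\pf We may assume that $M:=M_{2s}\ge8$ and that $M=\ti m_u$ with
$s<u\le2s$. Put $v:=\lfloor u/2\rfloor$ and $w:=\lceil u/2\rceil$, so that
$s/2\le v\le w\le s$. Let $|A|=n:=\lfloor M/4\rfloor$, and put
$S:=\sum_{i\in A}\pi_w(\ti\eta^i_v)$. This is the conditional expectation,
given $\om$ up to time $v$, of the number of pairs $(i,j)$ with $i\in A$
and $(i,0)\to(j,u)$. So $\E[S]=nM$, and $S$ is a weighted sum of the
indicators of the events $(i,0)\to B\times\{v\}$, with $B$ finite.

Let $\ga$ be a slow path on $[0,v]$, and consider a pair that is connected
in $\om^\ga$ but not in $\om$. Looking at the first and last new slabs, we
see that $i\in\Bi_{0,k}$ and $j\in\Fi_{u,k'}$ for some
$0\le k<u-k'\le v$. We take for $Y_\ga$ the conditional expectation of
$\sum_{k,k'}|\Bi_{0,k}||\Fi_{u,k'}|$. By Lemma~\ref{L:det},
Lemma~\ref{L:Jan} applies with $D=C\ell^2s^2M_sM$.

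If $S>nM/2$, then $\pi_w(\ti\eta^A_v)>M/2$. Applying (\ref{size}) from time
$v$ on, we find that
\[
\P\big[|\ti\eta^A_u|<n\big]\le\eps:=2\exp\big(-cM/(\ell^2s^2M_s)\big).
\]
Iterating this $k:=H\lceil\log_2(2n)\rceil$ times gives
$1-k\eps\le\P[\eta^A_{ku}\neq\emptyset]\le n\rho_k\le\frac12$. Since
$n\le X$, we have $k\le CX\ell$. Thus $\eps\ge c/(X\ell)$, which proves the
claim.\qed

By Lemma~\ref{L:doub} and (\ref{slow}),
\begin{equation}\label{quasi}
\log\bar m_s\le C\log(2s)\log(2s\ell)\qquad(1\le s\le X^2).
\end{equation}
Since $X\le2H\bar m_H$, it follows that $\log H\ge c\sqrt{\log X}$.

We can now fix our parameters. Let $q$ be the least integer such that
$N:=2^q$ satisfies $N\ge\ell^4$ and $V(\lfloor N^{1/3}\rfloor)\ge X^{50}$,
and put
\[
T:=2^{4000q^4}.
\]
Assumption (\ref{grow}) gives $q=o((\log X)^{1/8})$, so
$\log T=o(\sqrt{\log X})$. In particular $T^2<H$. By (\ref{slow}) and
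(\ref{quasi}),
\begin{equation}\label{param}
N\le T=X^{o(1)},\qquad\bar m_{T^2}=X^{o(1)},\qquad
\ti m_n\ge\tfrac14\quad(n\le T).
\end{equation}
We call a probability law on $\La\times\Z$ a step if its projection on
$\La$ is one. By Lemma~\ref{L:Nash} with $n=\lfloor N^{1/3}\rfloor$, every
convolution $P$ of probability laws on $\La\times\Z$ that contains $N$
steps satisfies
\begin{equation}\label{flat}
P\le2X^{-25}.
\end{equation}
Our goal is to find a function $J\ge0$ on $\La\times\Z$ such that
\begin{equation}\label{goal}
J\le\tau\,1_{\{1\le h\le T^2\}},\qquad J\le2X^{-25},\qquad|J|\ge N^{-19}.
\end{equation}

\subsection{Long-lived processes}

\begin{lemma}{\bf(Restarting)}\label{L:long}
If $\sum_{n=0}^T\sigma_n\ge12N$, then some $J$ satisfies (\ref{goal}).
\end{lemma}
\pf Since $\tau^\dagger_n(i)=\tau_n(i^{-1})$, we may exchange the process
and its dual (and $\De$ and $\De^{-1}$). So we assume that
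$\sum_{n=0}^T\rho_n\ge6N$.

Put $n_1:=1$. If $\eta_{n_k}\neq\emptyset$, let $i_k$ be its first site in
a fixed enumeration of $\La$, and put $x_k:=(i_k,n_k)$. Let $n_{k+1}$ be
the first integer time at which the process started from $x_k$ is extinct.
If $\eta_{n_k}=\emptyset$, stop. Define
\[
R(x):=e^{-h(x)/T}\sum_k\P[x_k=x].
\]
The event $x_k\leadsto y$ forces $n_k\le h(y)<n_{k+1}$. So for fixed $y$
these events are disjoint, and each implies $o\leadsto y$. The Markov
property gives $R*\tau\le\tau$, and hence
$R^{*N}\le R^{*N}*\tau\le\tau$.

For $n\ge1$, we have $\eta_n\neq\emptyset$ if and only if
$n_k\le n<n_{k+1}$ for some $k$ for which $x_k$ is defined. So
$u_n:=e^{-n/T}\rho_n$ satisfies the renewal equation
$u_n=\sum_{j=1}^nR_ju_{n-j}$, where $R_j$ is the mass of $R$ at height $j$.
Consequently, $u_n$ is the mass of $\sum_{k\ge0}R^{*k}$ at height $n$, and
\[
\frac1{1-|R|}=\sum_nu_n\ge2N .
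\]
Thus $|R^{*N}|\ge\frac12$, and the mass of $R^{*N}$ above height $T^2$ is
at most $\sum_{n>T^2}e^{-n/T}\le\frac14$. Finally,
$R(i,1)\ge e^{-1}\P[\eta_1=\{i\}]$, so $R/|R|$ is a step. By (\ref{flat}),
we can take $J:=R^{*N}1_{\{h\le T^2\}}$.\qed

\subsection{Short-lived processes}

In this subsection we assume that
\begin{equation}\label{short}
\sum_{n=0}^T\sigma_n\le12N,\qquad\mbox{and hence}\qquad
\sigma_n\le12N/n\quad(1\le n\le T).
\end{equation}
We first remove the dependence on $s$ from Lemma~\ref{L:doub}.

\begin{lemma}{\bf(Improved doubling)}\label{L:doub2}
Under (\ref{short}), $M_{2s}\le N^{13}M_s$ for all $1\le s\le T/N^3$.
\end{lemma}
\pf Suppose that $M:=M_{2s}>N^{13}M_s$. Take $u,v,w$ as in the proof of
Lemma~\ref{L:doub}, and put $\Theta:=N^7sM_s$. We claim that
\begin{equation}\label{cycle}
\pi_w(A)\ge\Theta\qquad\mbox{implies}\qquad
\P\big[\pi_w(\ti\eta^A_u)<\Theta\big]\le2N^{-4}.
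\end{equation}
Passing to a subset, we may assume that $\pi_w(A)\le2\Theta$. For
$i\in\ti\eta^A_w$, let $A_i:=\{j:(i,w)\to(j,u)\}$, and put
$S:=\sum_{i\in\ti\eta^A_w}\pi_w(A_i)$. This is the conditional expectation,
given $\om$ up to time $u$, of the number of pairs $(i,j)$ with
\[
A\times\{0\}\to(i,w)\to(j,w+u).
\]
In particular, $\E[S]\ge\Theta M$, and $S$ has the form required in
Lemma~\ref{L:Jan}.

Let $\ga$ be a slow path on $[0,u]$. For a pair that is counted in
$\om^\ga$ but not in $\om$, choose a connecting path. If it has no new slab
above $w$, then $i\in\Fi_{w,k}$ for some $k<w$, and $(i,w)\to(j,w+u)$ in
$\om$. The expected number of such pairs is at most $C\ell sM_sM$.
Otherwise $k_+<v\le w$ at the point $(i,w)$, so (E) applies there. Then
$i\in\Ei_{w,k}$ and $j\in\Fi_{w+u,k'}$, where $w+k<w+u-k'\le u$. By
Lemma~\ref{L:det} and (\ref{short}), the expected number of these pairs is
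at most $C\ell^2NsM_sM$. Lemma~\ref{L:Jan} now gives
$\P[S\le\Theta M/2]\le e^{-cN^4}$.

The expected number of nonempty sets $A_i$ is at most
$2\Theta\rho_v\le48\Theta N/s$. So with probability at least $1-N^{-4}$,
there are at most $48\Theta N^5/s$ of them. If in addition $S>\Theta M/2$,
then one of them has $\pi_w(A_i)\ge Ms/(96N^5)\ge\Theta$. Since
$A_i\subset\ti\eta^A_u$, this proves (\ref{cycle}).

Now let $W:=\pi_w(\ti\eta_v)$. We have $\E[W]=M$ and
$\E[W1_{\{W<\Theta\}}]\le\Theta\rho_v\le M/2$. By (\ref{size}),
$\E[W^2]\le\E[|\ti\eta_u|^2]\le C\ell sM^2$. Cauchy--Schwarz gives
$\P[W\ge\Theta]\ge c/(\ell s)$. Iterating (\ref{cycle}) $N^3$ times, we
obtain $\rho_{N^3s}\ge c/(Ns)$. This contradicts (\ref{short}).\qed

The next lemma is the heart of the argument. Its important feature is that
the lower bound on the mass of the output does not involve $|J_1|$. Write
$\hat J:=J/|J|$, and let $G_t:=\ti\tau1_{\{h\le t\}}$, so that
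$|G_t|=\chi_t$.

\begin{lemma}{\bf(Concatenation)}\label{L:glue}
Assume (\ref{short}), and let $1\le s\le t\le T$. Let $J_1,J_2\ge0$ be
nonzero functions with $J_1\le G_s$ and $J_2\le G_{3t}$. Suppose that
\begin{equation}\label{cond}
|J_1|\chi_t\ge s^2M_s^2 .
\end{equation}
Then there is a function $0\le J\le\ti\tau$, supported within the support
of $F:=G_t*J_1*J_2$, such that $|J|\ge N^{-9}|J_2|$ and the total variation
distance between $\hat J$ and $\hat F$ is at most $2N^{-3}$.
\end{lemma}
\pf Put $\phi_k:=J_k/\ti\tau\in[0,1]$, with $0/0:=0$, and
\[
W(y):=\sum_{x,x':\ h(x)\le t}\phi_1(x^{-1}x')\,\phi_2(x'^{-1}y)\,
1_{\{o\to x\to x'\to y\}} .
\]
Then $\E[W(y)]=F(y)$ and $\P[W(y)>0]\le\ti\tau(y)$, so
$F(y)^2\le\ti\tau(y)\E[W(y)^2]$. We expand $\sum_y\E[W(y)^2]$ as a sum over
$y$ and two pairs $(x,x')$ and $(z,z')$. We distinguish whether the
intervals $[h(x),h(x')]$ and $[h(z),h(z')]$ are disjoint.

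{\em Disjoint intervals.} By symmetry, assume that $h(z')<h(x)=:n$. Bound
$\phi_2(z'^{-1}y)$ by one, and replace $z'\to y$ by $z'\to\La\times\{n\}$.
The sum over $x'$ and $y$ then concerns only times after $n$, and it
contributes a factor $|J_1||J_2|$. The sum over $x$ gives $|\ti\eta_n|$. By
Lemma~\ref{L:path}, (F) and Lemma~\ref{L:det},
\[
\E\big[|\ti\eta_n|\,1_{\{o\to z\to z'\to\La\times\{n\}\}}\big]
\le C\ell\chi_t\,\ti\tau(z)\,\ti\tau(z^{-1}z')\,\rho_{n-h(z')} .
\]
We multiply by $\phi_1(z^{-1}z')$ and sum over $z,z',n$, using
(\ref{short}). The total contribution is at most
$C\ell N|J_1|\chi_t\,|F|$.

{\em Overlapping intervals.} Fix $x,x',y$. Each of $h(z)$ and $h(z')$ has
at most $3s$ possible values. By Lemma~\ref{L:path}, the total contribution
is at most $|F|$ times any uniform bound on
\begin{equation}\label{near}
\sum_{z,z'}\phi_1(z^{-1}z')\,\P[o\to z\to z'\to y\mbox{ in }\om^\ga],
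\end{equation}
where $\ga$ is a slow path from $o$ to $y$ and $z,z'$ have admissible
heights. For each pair $(z,z')$ that occurs, choose a connecting path.

Suppose first that this path has no new slab between $z$ and $z'$, so that
$z\to z'$ in $\om$. Let $k\le t$ be the minimum of $k_-$ at $z$ and $k_+$
at $z'$. Then either the site of $z$ lies in $\Fi_{h(z),k}$ and an
$\om$-open path of duration $k$ starts at $z'$, or the site of $z'$ lies in
$\Bi_{h(z'),k}$ and an $\om$-open path of duration $k$ ends at $z$. In both
cases, the three requirements concern disjoint time intervals. So these
pairs contribute to (\ref{near}) at most
\[
C\ell s|J_1|\sum_{k=0}^t\ti m_k\sigma_k\le C\ell N|J_1|\,(sM_s+\chi_t).
\]
Here we have split the sum at $k=s$ and used both parts of (\ref{short}).

If there is a new slab between $z$ and $z'$, then by (E) their sites lie in
$\Ei_{h(z),k}$ and $\Ei_{h(z'),k'}$, where $k,k'\le s$ and
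$h(z)+k<h(z')-k'$. By Lemma~\ref{L:det} and (\ref{short}), these pairs
contribute at most $C(\ell NsM_s)^2$.

We add up, using $\ell\le N$, $|J_1|\le2sM_s$ and (\ref{cond}). This gives
$\sum_y\E[W(y)^2]\le N^5|J_1|\chi_t|F|$. Since $|F|=\chi_t|J_1||J_2|$, it
follows that
\[
\sum_y\frac{\hat F(y)^2}{\ti\tau(y)}\le\frac{N^5}{|J_2|} .
\]
By Markov's inequality, the set where $N^{-8}|J_2|\hat F>\ti\tau$ has
$\hat F$-mass at most $N^{-3}$. Let $J$ be zero on this set and equal to
$N^{-8}|J_2|\hat F$ elsewhere.\qed

We do not know that $\ti m_n$ is monotone in $n$, so some care is needed to
satisfy (\ref{cond}).

\begin{lemma}{\bf(Choice of scales)}\label{L:scale}
Under (\ref{short}), there are integers $1=t_0,t_1,\ldots,t_q\le
T':=T/N^{200}$ such that
\begin{equation}\label{scale}
t_k\ge5t_{k-1}\qquad\mbox{and}\qquad
\chi_{t_{k-1}}\chi_{t_k}\ge N^{97}\big(t_{k-1}M_{t_{k-1}}\big)^2
\qquad(1\le k\le q).
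\end{equation}
\end{lemma}
\pf Call $t$ {\em $K$-good} if $\chi_t\ge tM_t/K$. The time $1$ is
$1$-good. Condition (\ref{scale}) holds if, for some $K\ge1$, all $t_k$ are
$K$-good and $t_k\ge K^2N^{97}t_{k-1}$.

Suppose first that $M_{T'}\le2^{1500q^3}$. By (\ref{param}), all $t\le T'$
are $K$-good with $K:=4\cdot2^{1500q^3}$. We take $t_k:=(K^2N^{97})^k$,
which is at most $T'$ for $k\le q$.

Suppose now that $M_{T'}>2^{1500q^3}$. By (\ref{size}) and (\ref{short}),
\[
\ti m_t^2\le\rho_t\,\E\big[|\ti\eta_t|^2\big]\le C\ell N\ti m_t\chi_t/t
\qquad(1\le t\le T).
\]
So every $t\le T$ with $\ti m_t=M_t$ is $N^3$-good. Let $t_k$ be the first
$t$ with $M_t>M_{N^{103}t_{k-1}}$. If $t_{k-1}\le T'$, then $103q$
applications of Lemma~\ref{L:doub2} give
$M_{N^{103}t_{k-1}}\le2^{1339q^2}M_{t_{k-1}}$. Also $M_{t+1}\le eM_t$. By
induction, for all $1\le k\le q$ the time $t_k$ exists, $t_k\le T'$, and
$M_{t_k}\le2^{1400q^2k}$. These times are $N^3$-good and satisfy
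$t_k>N^{103}t_{k-1}$, as required.\qed

\begin{lemma}{\bf(Iteration)}\label{L:short}
Under (\ref{short}), some $J$ satisfies (\ref{goal}).
\end{lemma}
\pf We construct functions $J^{(k)}\le G_{5t_k}$ with
$|J^{(k)}|\ge N^{-18}\chi_{t_k}$, starting with
$J^{(0)}:=\ti\tau1_{\{h=1\}}$. Given $J^{(k-1)}$, we apply
Lemma~\ref{L:glue} twice, with $s=5t_{k-1}$, $t=t_k$ and $J_1=J^{(k-1)}$.
Lemma~\ref{L:doub2} gives $M_s\le N^{39}M_{t_{k-1}}$, so (\ref{cond})
follows from (\ref{scale}). In the first application, we take $J_2=G_t$.
The output lives at heights at most $3t$, and we use it as $J_2$ in the
second application. The second output is $J^{(k)}$.

Define probability laws by
\[
P_0:=\hat J^{(0)},\qquad
P_k:=\hat G_{t_k}*P_{k-1}*\hat G_{t_k}*P_{k-1}*\hat G_{t_k}.
\]
The total variation distance $e_k$ between $\hat J^{(k)}$ and $P_k$
satisfies $e_0=0$ and $e_k\le2e_{k-1}+4N^{-3}$. Hence $e_q\le4N^{-2}$. The
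law $P_0$ is a step, and $P_q$ contains $2^q=N$ copies of it. By
(\ref{flat}), we can take $J:=N^{-18}(\hat J^{(q)}\wedge P_q)$.\qed

\subsection{Proof of Proposition~\ref{P:spread}}

By Lemmas~\ref{L:long} and \ref{L:short}, some $J$ satisfies (\ref{goal}).
For some $1\le s\le T^2$, the function $J(\,\cdot\,,s)$ has mass at least
$N^{-19}T^{-2}$. By (\ref{param}), it has all the required properties.\qed

\section{Proof of the main results}\label{S:proof}

\subsection{A differential inequality}

Define a function on $\La$ by
\[
\nabla_s:=\int_0^\infty\!\!\int_0^\infty
\tau^\dagger_u*\tau_u*\tau_s*\tau_w*\tau^\dagger_w\ \di u\,\di w .
\]

\begin{lemma}{\bf(Derivative of the susceptibility)}\label{L:diff}
Let $\dc<\de\le2$, $s\ge1$ and $Q\subset\La$. If $J:=\tau_s1_Q$ is nonzero
and $\sum_iJ(i)\nabla_s(i)\le|J|/50$, then
\[
-\chi'(\de)\ge\frac{c\,|J|^2}{s^3\bar m_s^5}\,\chi(\de)^2 .
\]
\end{lemma}
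\pf Consider the expected number of sites whose membership in $\eta_t$
changes when one arrow is added to $\om$. Let $I^{\rm i}_t$ be its integral
with respect to the intensity measure of the arrows. Define $I^{\rm r}_t$
in the same way for recovery marks. By Russo's formula
\cite[Ch.~19]{LP17}, $I^{\rm r}_t=-\de\,\partial_\de m_t$, and
$I^{\rm i}_t$ is the derivative of $m_t$ with respect to a common factor in
all infection rates. Multiplying all rates by the same factor rescales
time, so $I^{\rm i}_t-I^{\rm r}_t=t\,\partial_tm_t$. Since $m_t$ decays
exponentially and $|\partial_\de m_t|\le tm_t$ by (\ref{compare}), we can
integrate to get
\begin{equation}\label{infl}
\int_0^\infty(I^{\rm i}_t+I^{\rm r}_t)\,\di t=-2\de\chi'-\chi\le-4\chi'.
\end{equation}

Define a measure on pairs of nonempty finite sets by
\[
\mu(A,B):=\int_0^\infty\P[\eta_u=A]\,\di u\
\int_0^\infty\sum_k\P[\eta^{\dagger\,k}_w=B]\,\di w .
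\]
We write $\mu[\,\cdot\,]$ for the integral with respect to $\mu$. Note that
$\mu[\langle A,g,B\rangle]=\chi^2|g|$ for every $g\ge0$. Let
$f(A,B):=\P[\eta^A_s\cap B\neq\emptyset]$. Given $\om$ outside the time
interval $[u,u+s]$, the event $k\in\eta_{u+s+w}$ has probability $f(A,B)$,
where $A=\eta_u$ and $B=\{j:(j,u+s)\leadsto(k,u+s+w)\}$. We bound its
conditional variance by the Poincar\'e inequality for Poisson processes
\cite[Ch.~18]{LP17}, sum over $k$, and integrate over $u$ and $w$. For
fixed $u+s+w$, each time lies in $[u,u+s]$ for a set of $u$ of measure at
most $s$. So (\ref{infl}) gives
\begin{equation}\label{poin}
\mu[f(1-f)]\le-4s\chi'.
\end{equation}

Let $Z=Z(A,B)$ be as in (\ref{Zdef}). Put $z:=\E[Z]=\langle A,J,B\rangle$
and $p:=\langle A,\tau_s,B\rangle$. Then $z\le p$ and $f\le p$. By shift
invariance,
\[
\mu[zp]=\sum_kJ(k)\,(g*\tau_s*g^\dagger)(k),\qquad\mbox{where}\quad
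g(k):=\int_0^\infty\sum_i\P[i,ik\in\eta_t]\,\di t
\]
and $g^\dagger$ is the same function for $\eta^\dagger$. Formula
(\ref{cov}) gives $g\le(1+3\chi)\int_0^\infty\tau^\dagger_u*\tau_u\,\di u$,
and similarly for $g^\dagger$. Since $1+3\chi\le5\chi$, our hypothesis
yields $\mu[zp]\le\frac12\chi^2|J|$. Using Lemma~\ref{L:Z}, we obtain
\[
\mu[z(1-f)]\ge\tfrac12\chi^2|J|,\qquad
\mu\big[\E[Z^2]\big]\le\mu[zp]+\chi^2|\xi_s|\le C\chi^2s^2\bar m_s^5 .
\]
Since $\P[Z>0]\le f$, we have $z^2\le f\,\E[Z^2]$. By Cauchy--Schwarz,
\[
\mu[z(1-f)]^2\le\mu[f(1-f)]\;\mu\big[\E[Z^2]\big].
\]
Together with (\ref{poin}), this proves the lemma.\qed

\begin{lemma}{\bf(Subpolynomial growth)}\label{L:sub}
One has $\bar m_t(\dc)=t^{o(1)}$ as $t\to\infty$.
\end{lemma}
\pf Let $\de\downarrow\dc$, and let $X,s,J$ be as in
Proposition~\ref{P:spread}. Put $Q:=\{i:\tau_s(i)\le X^{-10}\}$. Its
complement has at most $m_sX^{10}$ elements, so
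\begin{equation}\label{Qmass}
|\tau_s1_Q|\ge|J|-m_sX^{-10}\ge X^{-o(1)}.
\end{equation}
By (\ref{mchi}), $|\nabla_s|=m_s(\int_0^\infty m_u^2\,\di u)^2\le8X^5$.
Hence $\sum_{i\in Q}\tau_s(i)\nabla_s(i)\le8X^{-5}$, and
Lemma~\ref{L:diff} gives $-\chi'\ge\chi^{2-o(1)}$. Integrating from $\dc$,
where $\chi$ diverges, we find that $\chi(\dc+\eps)\le\eps^{-1-o(1)}$. By
(\ref{mchi}) and (\ref{compare}),
$\sqrt{m_t(\dc)}\le e\,\chi(\dc+1/t)/t\le t^{o(1)}$.\qed

\subsection{Decay of the two-point function}

Proposition~\ref{P:spread} shows that a part of the mass spreads. We now
show that almost all of it does.\medskip

\pf[ of Theorem~\ref{T:main}~(e)] Fix $p\ge10$ and let $t\to\infty$. Apply
Proposition~\ref{P:spread} at a recovery rate for which $X=t^p$. Then lower
the recovery rate to $\dc$, which only increases $\tau_s$. From now on, all
quantities refer to $\dc$. Put
\[
Q:=\{i:\tau_s(i)\le X^{-10}\},\qquad Q':=\{i:\tau_s(i)>X^{-5}\},\qquad
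n:=\lfloor t^{1/3}\rfloor .
\]
We have $s=t^{o(1)}$, $\bar m_t=t^{o(1)}$ and $|Q'|\le m_sX^5$. As in
(\ref{Qmass}), $|\tau_s1_Q|\ge t^{-o(1)}$.

A {\em chain} of length $k$ is a sequence $0=i_0,\ldots,i_k$ with
$(i_l,ls)\leadsto(i_{l+1},(l+1)s)$ for all $l<k$. Its {\em increments} are
the elements $i_l^{-1}i_{l+1}$. Let $\beta_k$ be the expected number of
endpoints of chains of length $k$ with all increments in $Q'$. This
sequence is submultiplicative. We claim that
\begin{equation}\label{beta}
\beta_k<\tfrac12\qquad\mbox{for some }k\le n .
\end{equation}

Suppose not. For $0\le k<n$, consider the chains of length $n$ ending at
$j$ that have $i_k^{-1}i_{k+1}\in Q$ and all other increments in $Q'$. Let
$Z_k(j)$ be the number of pairs $(i_k,i_{k+1})$ occurring in them. Then
\[
\sum_j\E[Z_k(j)]=\beta_k\,|\tau_s1_Q|\,\beta_{n-k-1}\ge t^{-o(1)}.
\]
Put $A:=\eta_{ks}$ and $B_j:=\{i:(i,(k+1)s)\leadsto(j,ns)\}$. By shift
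invariance and (\ref{second}), every $g\ge0$ satisfies
\begin{equation}\label{AB}
\sum_j\E\big[\langle A,g,B_j\rangle\big]\le\bar m_t^2|g|,\qquad
\sum_j\E\big[|A||B_j|\langle A,g,B_j\rangle\big]\le t^3|g| .
\end{equation}
Given $A$ and $B_j$, the variable $Z_k(j)$ is dominated by a copy of
$Z(A,B_j)$ from (\ref{Zdef}). The mean of the latter is at most
$X^{-10}|A||B_j|$, and also at most $\langle A,\tau_s,B_j\rangle$. By
Lemma~\ref{L:Z} and (\ref{AB}),
\[
\sum_j\E[Z_k(j)^2]\le X^{-10}t^3m_s+\bar m_t^2|\xi_s|\le t^{o(1)}.
\]
Cauchy--Schwarz gives $\sum_j\P[Z_k(j)>0]\ge t^{-o(1)}$, uniformly in $k$.

If $Z_{k'}(j)>0$ for some $k'\neq k$, then
$\langle A,1_{Q'},B_j\rangle\ge1$. Using (\ref{AB}) again,
\[
\sum_j\P[Z_k(j)>0,\ Z_{k'}(j)>0]\le X^{-10}t^3|Q'|\le t^{-1}.
\]
By the Bonferroni inequality, $m_{ns}\ge nt^{-o(1)}-n^2t^{-1}$. This
contradicts Lemma~\ref{L:sub}, and so (\ref{beta}) holds.

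With $k$ as in (\ref{beta}), a chain of length $n^2$ with all increments in
$Q'$ exists with probability at most $\beta_{kn}\le2^{-n}$. If there is no
such chain, then every open path from $o$ to $(i,t)$ has an increment
outside $Q'$ among its first $n^2$ increments; note that $n^2s\le t$.
Therefore, for large $t$,
\[
\tau_t(i)\le2^{-n}+\sum_{l<n^2}
\big(\tau_{ls}*(\tau_s1_{\La\setminus Q'})*\tau_{t-(l+1)s}\big)(i)
\le2^{-n}+n^2\bar m_t^2X^{-5}\le t^{-2p}.
\]
\qed

\subsection{The critical exponents}

\pf[ of Theorem~\ref{T:main}~(a) and (c)] At $\dc$, put
$v:=\max\{u,s,w\}$. The integrand in $\nabla_s$ is at most
$\bar m_v^4\sup_i\tau_v(i)$. By part (e) and Lemma~\ref{L:sub}, this is at
most $Cv^{-4}$. So we can fix $s$ such that $\nabla_s\le1/50$ at $\dc$, and
hence for all $\de\ge\dc$. Lemma~\ref{L:diff} with $Q=\La$ gives
$-\chi'\ge c\chi^2$ on $(\dc,2]$. Integrating, we get
$\chi(\dc+\eps)\le C/\eps$. Since $m_t\ge e^{rt}$, we have $r\le-1/\chi$.
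The lower bounds in (a) and (c) follow from (\ref{known}) and
(\ref{compare}). Finally, $\sqrt{m_t(\dc)}\le e\,\chi(\dc+1/t)/t\le C$ for
$t\ge1$.\qed

\pf[ of Theorem~\ref{T:main}~(b) and (d)] At $\dc$, part (a) and
(\ref{second}) give $\rho_t\ge m_t^2/\E[|\eta_t|^2]\ge c/t$.

For the upper bound, note that at any recovery rate,
\[
\rho_{2t}\le\E\big[1\wedge\rho_t|\eta_t|\big]
\le\sqrt{\rho_t}\;\E\big[\sqrt{|\eta_t|}\,\big]
\le\rho_t\sqrt{m_t}\le\rho_t\,\chi/t .
\]
By part (c), there is a constant $K$ such that, for $t\ge K$ and
$\eps:=K/t$, one has $\rho_{2t}(\dc+\eps)\le\frac18\rho_t(\dc)$. Let
$P_\eps$ be the law of $(\eta_u)_{u\le2t}$ with recovery rate $\dc+\eps$.
Its relative entropy with respect to $P_0$ is
\[
\Big((\dc+\eps)\log\big(1+\tfrac\eps\dc\big)-\eps\Big)
\int_0^{2t}m_u(\dc+\eps)\,\di u
\le\frac{\eps^2}{\dc}\,\chi(\dc+\eps)\le C\eps .
\]
Relative entropy dominates $\int(\sqrt{\di P_0}-\sqrt{\di P_\eps})^2$.
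Hence $P_0(U)\le2P_\eps(U)+C\eps$ for every event $U$. It follows that
\[
\rho_{2t}(\dc)\le\tfrac14\rho_t(\dc)+C/t\qquad(t\ge K),
\]
so $t\rho_t(\dc)$ is bounded. This proves (b).

By (\ref{compare}) and (b),
$\theta(\dc-\eps)\le\rho_{1/\eps}(\dc-\eps)\le e\rho_{1/\eps}(\dc)\le
C\eps$. The lower bound in (d) is part of (\ref{known}).\qed

\pf[ of Corollary~\ref{C:main}] By irreducibility, $\La$ is an increasing
union of subgroups generated by finite subsets $\De$ of $\{i:a(0,i)>0\}$.
If $\La$ is finitely generated, then one of these subgroups is $\La$. If
$\La$ is nonamenable, then one of them is nonamenable and hence grows
exponentially. In both cases, (\ref{grow}) holds.\qed

\begin{thebibliography}{OAI26}\small

\bibitem[AJ07]{AJ07} M.~Aizenman and P.~Jung. On the critical behavior at
the lower phase transition of the contact process. {\em ALEA} 3 (2007).

\bibitem[AN84]{AN84} M.~Aizenman and C.M.~Newman. Tree graph inequalities
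and critical behavior in percolation models. {\em J.\ Stat.\ Phys.} 36
(1984).

\bibitem[BW98]{BW98} D.J.~Barsky and C.C.~Wu. Critical exponents for the
contact process under the triangle condition. {\em J.\ Stat.\ Phys.} 91
(1998).

\bibitem[CS26]{CS26} C.~Campailla and J.M.~Swart. Equivalence of finite and
infinite survival and sharpness of the phase transition for additive
particle systems. arXiv:2611.11441.

\bibitem[CS93]{CS93} T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour
les groupes et les vari\'et\'es. {\em Rev.\ Mat.\ Iberoamericana} 9 (1993).

\bibitem[DM23]{DM23} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm
exponent for dependent percolation models. {\em Probab.\ Theory Related
Fields} 185 (2023).

\bibitem[Dur84]{Dur84} R.~Durrett. Oriented percolation in two dimensions.
{\em Ann.\ Probab.} 12 (1984).

\bibitem[Gri84]{Gri84} R.I.~Grigorchuk. Degrees of growth of finitely
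generated groups and the theory of invariant means. {\em Izv.\ Akad.\ Nauk
SSSR Ser.\ Mat.} 48 (1984).

\bibitem[HH13]{HH13} R.~van der Hofstad and M.~Holmes. The survival
probability and $r$-point functions in high dimensions. {\em Ann.\ of
Math.} 178 (2013).

\bibitem[Hut22]{Hut22} T.~Hutchcroft. On the derivation of mean-field
percolation critical exponents from the triangle condition.
arXiv:2106.06400.

\bibitem[Jan90]{Jan90} S.~Janson. Poisson approximation for large
deviations. {\em Random Structures Algorithms} 1 (1990).

\bibitem[KN09]{KN09} G.~Kozma and A.~Nachmias. The Alexander--Orbach
conjecture holds in high dimensions. {\em Invent.\ Math.} 178 (2009).

\bibitem[LP17]{LP17} G.~Last and M.~Penrose. {\em Lectures on the Poisson
Process.} Cambridge University Press, 2017.

\bibitem[OAI26]{OAI26} OpenAI. Nonuniqueness of percolation on nonamenable
quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

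\bibitem[RW15]{RW15} O.~Riordan and L.~Warnke. The Janson inequalities for
general up-sets. {\em Random Structures Algorithms} 46 (2015).

\bibitem[Sak01]{Sak01} A.~Sakai. Mean-field critical behavior for the
contact process. {\em J.\ Stat.\ Phys.} 104 (2001).

\bibitem[Sch98]{Sch98} R.H.~Schonmann. The triangle condition for contact
processes on homogeneous trees. {\em J.\ Stat.\ Phys.} 90 (1998).

\bibitem[Sch01]{Sch01} R.H.~Schonmann. Multiplicity of phase transitions
and mean-field criticality on highly non-amenable graphs. {\em Comm.\
Math.\ Phys.} 219 (2001).

\bibitem[Swa07]{Swa07} J.M.~Swart. Extinction versus unbounded growth.
Habilitation thesis, arXiv:math/0702095.

\bibitem[Swa09]{Swa09} J.M.~Swart. The contact process seen from a typical
infected site. {\em J.\ Theoret.\ Probab.} 22 (2009). arXiv:math/0507578.

\bibitem[Swa18]{Swa18} J.M.~Swart. A simple proof of exponential decay of
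subcritical contact processes. {\em Probab.\ Theory Related Fields} 170
(2018). arXiv:1603.09142.

\bibitem[Wu95]{Wu95} C.C.~Wu. The contact process on a tree: behavior near
the first phase transition. {\em Stochastic Process.\ Appl.} 57 (1995).

\end{thebibliography}

\end{document}
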